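\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\les}{\lesssim}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mac}{m_\infty^{\mathrm{ac}}}
\newcommand{\msing}{m_\infty^{\mathrm{sing}}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{remark}{Remark}

\title{Large-data modified scattering for repulsive Bose-Fermi mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Modified scattering for the Vlasov-Hartree system has so far been known for small data. We treat repulsive Coulomb interactions and data of any size. Without symmetry assumptions, we prove that the bosons scatter in $H^1$ with a logarithmic phase correction, and that the fermion distribution converges strongly, locally in phase space, along the modified free flow. The fermionic mass missed by the limit is exactly that of the singular part of the asymptotic velocity distribution. This singular part lives on a set of dimension at most one and vanishes for all axisymmetric data; whether it always vanishes is left open. For large data close to spherical symmetry we also obtain the sharp decay rates. The same argument gives large-data modified scattering for the defocusing Coulomb Hartree equation.
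\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Vlasov-Hartree system}

This paper concerns the long-time behavior of large solutions to
\begin{equation}\label{VH}
\begin{split}
\p_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,&\qquad E=-\nabla V*|\phi|^2,\\
i\p_t\phi+\tfrac12\Delta\phi=(V*\rho)\phi,&\qquad \rho=\int f\,dv,
\end{split}
\end{equation}
where $x,v\in\R^3$ and $V(x)=1/(4\pi|x|)$ is the repulsive Coulomb potential. C\'ardenas, Miller and Pavlovi\'c \cite{CMP} derived this type of system as a mean-field description of a cold Bose-Fermi mixture. The function $f\geq0$ is the phase-space density of the fermions, $\phi$ is the wavefunction of the condensate, and each species moves in the field of the other.

For small data, modified scattering was proved by Huang and Xie \cite{HX1} and by Cavanagh \cite{C2}. The latter work, which is our starting point, allows discontinuous $f$. The small-data theory was extended to very slowly decaying potentials in \cite{HX2}. For large data, Cavanagh \cite{C1} proved global well-posedness, the bounds $\|\rho(t)\|_{L^{5/3}}\les t^{-3/5}$ and $\|\phi(t)\|_{L^6}\les t^{-1/2}$, and an $O(\ln^2t)$ bound on the velocity support. These rates are much slower than the free ones, and we know of no earlier scattering result for large data. There is a similar gap for the two parent equations.

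\medskip
\textbf{a. The Hartree equation.} Small solutions were described by Hayashi and Naumkin \cite{HN}; see also \cite{KP}. Modified wave operators exist for large final states \cite{GV2,Nak}. For large initial data in the defocusing case, Hirata \cite{Hir} obtained weak convergence of a phase-corrected profile; see \cite{Xie} for a recent account. For critical power nonlinearities, Georgiev and Ozawa \cite{GO} proved completeness assuming control of the $L^\infty$ norm.

\medskip
\textbf{b. The Vlasov-Poisson system.} Sharp decay for small data goes back to Bardos and Degond \cite{BD}, and modified scattering to \cite{CK,IPWW}. For large repulsive data there are the weak decay estimates of Illner and Rein \cite{IR} and Perthame \cite{Per}; see also \cite{Wang} on the velocity support. Sharp decay is known in spherical symmetry \cite{Hor,Pan1}, and Pankavich \cite{Pan2} derived modified scattering from an assumed decay rate of the field.

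\subsection{Main results}

We assume throughout that
\begin{equation}\label{H}
0\leq f_0\in L^\infty(\R^6)\text{ has compact support},\qquad \phi_0\in H^s\text{ for some }s\in(\tfrac32,2),\qquad |x|\phi_0\in L^2.
\end{equation}
Let $\Phi_t(z)=(X(t,z),\dot X(t,z))$ be the characteristic flow, so that $\ddot X=E(t,X)$ and $\Phi_0(z)=z$. Let $m(t,v)=\int f(t,x,v)dx$.

\begin{thm}[Modified scattering]\label{main}
Assume \eqref{H}. Then $v_\infty(z)=\lim_{t\to\infty}\dot X(t,z)$ exists uniformly in $z$. The image $m_\infty$ of $f_0\,dz$ under $v_\infty$ is a compactly supported measure, and it is the weak limit of both $m(t,v)dv$ and $t^3\rho(t,tv)dv$. Let $m_\infty=\mac+\msing$ be its Lebesgue decomposition.

(i) (Hartree asymptotics) There is $\phi_\infty$ with $\jb{y}\phi_\infty\in L^2$ such that, as $t\to\infty$,
\begin{gather}
\Big\|\phi(t,x)-\frac{e^{i|x|^2/2t}}{(it)^{3/2}}e^{-i\ln(t)(V*m_\infty)(x/t)}\phi_\infty\big(\tfrac xt\big)\Big\|_{L^2_x}\to0,\label{phiL2}\\
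\big\|\phi(t)-e^{it\Delta/2}\mathcal F^{-1}\big(e^{-i\ln(t)V*m_\infty}\phi_\infty\big)\big\|_{H^1}\to0.\label{phiH1}
\end{gather}

(ii) (Vlasov asymptotics) Let $E_\infty=-\nabla V*|\phi_\infty|^2$ and $\M_t(x,v)=(x+vt-\ln(t)E_\infty(v),v)$. There is $f_\infty\in L^1\cap L^\infty$ such that
\begin{equation}\label{floc}
f(t)\circ\M_t\to f_\infty\quad\text{in }L^p_{\mathrm{loc}}(\R^6),\qquad 1\leq p<\infty.
\end{equation}
Moreover,
\begin{equation}\label{defect}
\Big(\int f_\infty\,dx\Big)dv=\mac,\qquad \lim_{t\to\infty}\|f(t)\circ\M_t-f_\infty\|_{L^1(\R^6)}=\msing(\R^3).
\end{equation}
\end{thm}

Thus $\msing$ is the only possible obstruction to global convergence. We call the data \emph{axisymmetric} if there is $k\in\mathbb Z$ such that $f_0(O_\theta x,O_\theta v)=f_0(x,v)$ and $\phi_0(O_\theta x)=e^{ik\theta}\phi_0(x)$ for all rotations $O_\theta$ about the $x_3$-axis.

\begin{thm}[The singular part]\label{sing}
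Assume \eqref{H}.

(i) The measure $\msing$ has no atoms and is carried by a set of Hausdorff dimension at most $1$.

(ii) For axisymmetric data $\msing=0$. Hence $f(t)\circ\M_t\to f_\infty$ in $L^p(\R^6)$ for all $1\leq p<\infty$.
\end{thm}

The last theorem gives rates. For $R>0$, let $\mathcal D_R$ be the set of data with
$$0\leq f_0\leq R\,\mathbf 1_{\{|z|\leq R\}},\qquad \|\phi_0\|_{H^s}+\|\jb{x}^s\phi_0\|_{L^2}\leq R.$$

\begin{thm}[Decay estimates]\label{decay}
For every $R>0$ and $s\in(\frac32,2)$ there is $\eps>0$ with the following property. Suppose that $(\tilde f_0,\tilde\phi_0)\in\mathcal D_R$ is spherically symmetric, or has one component equal to zero. If $(f_0,\phi_0)\in\mathcal D_R$ and $\|f_0-\tilde f_0\|_{L^1}+\|\phi_0-\tilde\phi_0\|_{L^2}\leq\eps$, then
$$\|\rho(t)\|_{L^\infty}\les\jb t^{-3},\qquad\|\phi(t)\|_{L^\infty}\les\jb t^{-3/2},\qquad\|E(t)\|_{L^\infty}\les\jb t^{-2}.$$
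In particular $m_\infty\in L^\infty$, and \eqref{floc} holds in $L^p(\R^6)$. For $0<\delta<\frac12(s-\frac32)$ and $2\leq p\leq\infty$, the difference in \eqref{phiL2} is $O(t^{-\delta-3(1/2-1/p)})$ in $L^p$.
\end{thm}

\begin{cor}\label{hartree}
Let $\phi$ solve $i\p_t\phi+\frac12\Delta\phi=(V*|\phi|^2)\phi$ with $\phi_0\in H^1(\R^3)$ and $|x|\phi_0\in L^2$. Then \eqref{phiL2} and \eqref{phiH1} hold for some $\phi_\infty$, with $m_\infty=|\phi_\infty|^2$.
\end{cor}

\begin{remark}
The corrections in Theorem \ref{main} are the ones found for small data in \cite{C2}; the time-independent phase appearing there is absorbed in $\phi_\infty$. The case $(\tilde f_0,\tilde\phi_0)=0$ of Theorem \ref{decay} is the small-data regime.
\end{remark}

\begin{remark}
Theorem \ref{main} is false for attractive interactions. In that case, multiplying nonzero $f_0$ and $|\phi_0|^2$ by a large constant makes the energy negative, so $\|V*|\phi(t)|^2\|_{L^\infty}$ stays bounded below. But \eqref{phiL2}, with any real phase, forces $\sup_a\|\phi(t)\|_{L^2(B(a,L))}\to0$ for each $L$. Since $\phi$ is bounded in $H^1$, Hardy's inequality would then give $\|V*|\phi(t)|^2\|_{L^\infty}\to0$.
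\end{remark}

\subsection{Difficulties and sketch of the proof}

Small-data proofs first establish the free decay rates and then deduce scattering. Those rates are unknown for large data. We use instead the dissipation in the pseudoconformal law,
$$\int_1^\infty\Big(\|(x+it\nabla)\phi\|_{L^2}^2+\iint|x-tv|^2f\,dxdv\Big)\frac{dt}{t^2}<\infty.$$

\textbf{a. The Hartree part.} In the variables $y=x/t$ and $\sigma=1/t$, the rescaled wavefunction lies in $L^2_\sigma H^1_y$, as the solution of a parabolic equation would. This bounds the entropy of the rescaled density and so rules out concentration. The rescaled potential converges at a polynomial rate in $L^1_{\mathrm{loc}}$, which is too weak to multiply an $L^2$ function. We therefore renormalize, in the spirit of DiPerna and Lions \cite{DL}, by a bounded function that commutes with phase rotations. Its time derivative lies in $L^2H^{-1}+L^1$, and a trace lemma of the type proved by Porretta \cite{Por} gives a strong limit at $\sigma=0$.

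\medskip
\textbf{b. The Vlasov part.} Almost every fermion stays within $o(\sqrt t)$ of a ray. Along Lebesgue-almost every ray, the force converges at an integrable rate throughout such a neighborhood. The maximal function method of Crippa and De Lellis \cite{CDL} then makes the backward flows converge, which yields Theorem \ref{main}(ii).

For Theorem \ref{sing} we must keep fermions from accumulating on the exceptional rays. It suffices to integrate $t|\nabla E|$, in a suitable sense, along almost every trajectory. Under axial symmetry this follows from two-dimensional inequalities. In general we use a Morawetz estimate with the Lin-Strauss weight \cite{LS}, centered on the trajectory and cut off at distance $\sqrt t$.

\subsection{Future questions}

We have not proved that $\msing=0$ for all data satisfying \eqref{H}. Dimension one is the scaling threshold of our argument, since it is where the Coulomb potential of a measure becomes infinite. Sharp $L^\infty$ decay for general large data also remains open.

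\subsection{Plan of the paper}

Section \ref{prelim} contains the a priori estimates. Theorem \ref{sing} is proved in Section \ref{ferm}, except for its last sentence, which follows from \eqref{defect} and interpolation. Section \ref{boson} proves Theorem \ref{main}(i) and Corollary \ref{hartree}. Section \ref{asymp} proves Theorem \ref{main}(ii) and Theorem \ref{decay}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

The Fourier transform $\mathcal F$ is unitary, $\jb x=\sqrt{2+|x|^2}$, $B_R=B(0,R)$, and $\mathsf M$ is the Hardy-Littlewood maximal operator. We write $\mathcal S$ for the support of $f_0$, and ``$f_0$-a.e.'' refers to the measure $f_0\,dz$. When two characteristics are compared, the prefix $\delta$ denotes their difference. Implicit constants may depend on the data but not on time.

\subsection{The pseudoconformal law}

We use the following facts from \cite{C1}. Under \eqref{H}, the system has a unique global solution with $\phi\in C([0,\infty);H^s)$ and $f(t)=f_0\circ\Phi_t^{-1}$. Each $\Phi_t$ is a measure-preserving $C^1$ diffeomorphism, the two masses and the energy are conserved, and
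\begin{equation}\label{Lip}
\|\nabla V*|h|^2\|_{W^{1,\infty}}\les\|h\|_{H^s}^2.
\end{equation}
On bounded time intervals $\rho$ is bounded with bounded support. Hence $V*\rho\in C_tW^{1,\infty}$ and $x\phi\in C_tL^2$.

For $t\geq1$ we pass to pseudoconformal variables, as in \cite{FOPW,HX2}:
$$\phi(t,x)=\frac{e^{i|x|^2/2t}}{(it)^{3/2}}u\big(t,\tfrac xt\big),\qquad\gamma(t,y,\eta)=f\big(t,ty,y+\tfrac\eta t\big),\qquad Y=\frac Xt,\qquad P=t\dot X-X.$$
The map $z\mapsto(Y,P)(t,z)$ preserves measure. Put
$$n=|u|^2,\qquad\varrho=\int\gamma\,d\eta=t^3\rho(t,ty),\qquad U=V*n,\qquad W=V*\varrho,\qquad F=-\nabla U=t^2E(t,ty).$$
Then $u\in C([1,\infty);H^1)$ and
\begin{equation}\label{eqs}
i\p_tu+\frac1{2t^2}\Delta u=\frac1tWu,\qquad\dot Y=\frac P{t^2},\qquad\dot P=\frac1tF(t,Y).
\end{equation}
Define $j_B=\operatorname{Im}(\bar u\nabla u)$, $j_F=\int\eta\gamma\,d\eta$, and
$$\mu=n+\varrho,\qquad j=j_B+j_F,\qquad\Pi=\operatorname{Re}(\nabla u\otimes\nabla\bar u)+\int\eta\otimes\eta\,\gamma\,d\eta.$$
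Since $u\in C_tH^1$ and $W\in C_tW^{1,\infty}$, the usual balance laws hold in distributions:
\begin{gather}
t^2\p_tn+\Div j_B=0,\qquad t^2\p_t\varrho+\Div j_F=0,\label{mass}\\
t^2\p_tj+\Div\Pi=\tfrac14\nabla\Delta n-t(n\nabla W+\varrho\nabla U).\label{mom}
\end{gather}
Finally, let
$$\K(t)=\frac12\int\operatorname{tr}\Pi\,dy=\frac12\|\nabla u\|_{L^2}^2+\frac12\int|P|^2f_0\,dz,\qquad e=\mu+t^{-1}\operatorname{tr}\Pi+nW+\varrho U.$$
Every term of $e$ is nonnegative, and $|j_B|+|j_F|\les t^{1/2}e$. The next lemma is the integrated form of the pseudoconformal identity of \cite{C1}.

\begin{lem}\label{pc}
We have $\K(t)\les t$, $\|e(t)\|_{L^1}\les1$ and $\int_1^\infty\K(t)t^{-2}dt<\infty$. For bounded Lipschitz $\zeta$ and $t'\geq t\geq 1$,
\begin{equation}\label{weak}
\Big|\int\zeta\,(n(t')-n(t))\Big|+\Big|\int\zeta\,(\varrho(t')-\varrho(t))\Big|\les t^{-1/2}\|\nabla\zeta\|_{L^\infty}.
\end{equation}
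\end{lem}

\begin{proof}
Let $\mathcal P=\int nW=\int\varrho U\geq0$ and $D=\int(\nabla W\cdot j_B+\nabla U\cdot j_F)$. By \eqref{eqs}, $\K'=-D/t$, and by \eqref{mass}, $\mathcal P'=D/t^2$. Therefore
$$\frac{\K(t)}t+\mathcal P(t)+\int_1^t\frac{\K(\tau)}{\tau^2}d\tau=\K(1)+\mathcal P(1).$$
This gives the first three claims. The last follows from \eqref{mass} and $\|j_B\|_{L^1}+\|j_F\|_{L^1}\les t^{1/2}$.
\end{proof}

\subsection{Potential estimates}

Let $V^r(y)=\frac1{4\pi}(|y|^2+r^2)^{-1/2}$. For $0\leq k\leq2$ and $0\leq\theta\leq2$,
\begin{equation}\label{Vr}
|\nabla^kV^r(y)|\les(|y|+r)^{-1-k},\qquad|\nabla^k(V-V^r)(y)|\les r^\theta|y|^{-1-k-\theta}.
\end{equation}
Two points $a,b$ can be joined outside the open ball of radius $\min(|a|,|b|)$ by a path of length $O(|a-b|)$. So if $|\nabla\zeta(y)|\leq\kappa(|y|)$ with $\kappa$ nonincreasing, then
\begin{equation}\label{two}
|\zeta(a)-\zeta(b)|\les|a-b|\big(\kappa(|a|)+\kappa(|b|)\big).
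\end{equation}
We also recall that for Lipschitz $\zeta$ and $1<p<\infty$,
\begin{equation}\label{max}
|\zeta(a)-\zeta(b)|\les|a-b|\big(\mathsf M|\nabla\zeta|(a)+\mathsf M|\nabla\zeta|(b)\big),\qquad\big\|\mathsf M|\nabla^2V*h|\big\|_{L^p}\les\|h\|_{L^p}.
\end{equation}

\begin{lem}\label{force}
We have $\|F(t)\|_{L^\infty}\les\|\nabla u(t)\|_{L^2}^2$. If $0<r\leq2t^{-1/2}$ and $|y-v|\leq r$, then
$$|F(t,y)+(\nabla V^r*n)(t,v)|\les\int\frac{r\,e(t,y')\,dy'}{(|v-y'|+r)^3},\qquad|F(t,y)|\les\int\frac{e(t,y')\,dy'}{(|v-y'|+r)^2}.$$
\end{lem}

\begin{proof}
The first claim is Hardy's inequality. For the second, we integrate $\nabla V^r(v-y')-\nabla V(y-y')$ against $n(y')$. When $|v-y'|>2r$, this kernel is $O(r|v-y'|^{-3})$. When $|v-y'|\leq2r$, it is $O(|y-y'|^{-2})$. Hardy's inequality, applied to $u$ times a cutoff, bounds the contribution of the latter region by a multiple of
$$\int_{B(v,4r)}(|\nabla u|^2+r^{-2}n)\les r^{-2}\int_{B(v,4r)}e.$$
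The third claim follows from the second and \eqref{Vr}.
\end{proof}

\section{Analysis of the fermionic part}\label{ferm}

\subsection{Asymptotic velocities}

By Lemmas \ref{pc} and \ref{force}, $\int_0^\infty\|E(t)\|_{L^\infty}dt<\infty$. So $\dot X(t,z)$ converges uniformly to a continuous function $v_\infty(z)$, and $Y(t,z)\to v_\infty(z)$ as well. This proves the assertions preceding (i) in Theorem \ref{main}. It also shows that the velocity support stays bounded, so that
\begin{equation}\label{crude}
\|\varrho(t)\|_{L^\infty}\les t^3.
\end{equation}
By Lemma \ref{pc}, Fubini and Cauchy-Schwarz, for $f_0$-a.e. $z$,
\begin{equation}\label{parab}
\int_1^\infty\frac{|P|^2}{t^2}dt<\infty,\qquad|Y(t)-v_\infty|\leq\int_t^\infty\frac{|P|}{\tau^2}d\tau=o(t^{-1/2}).
\end{equation}

The following criterion gives absolute continuity.

\begin{lem}\label{crit}
Let $A\subset\R^6$ and $h:[T_0,\infty)\times A\to[0,\infty]$ be measurable. Suppose that for all $z,z'\in A$ and $t\geq T_0$,
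\begin{equation}\label{hlip}
|F(t,Y(t,z))-F(t,Y(t,z'))|\leq\big(h(t,z)+h(t,z')\big)|Y(t,z)-Y(t,z')|,
\end{equation}
and that $\int_{T_0}^\infty h(t,z)t^{-2}dt<\infty$ for $f_0$-a.e. $z\in A$. Then the image of $\mathbf 1_Af_0\,dz$ under $v_\infty$ is absolutely continuous.
\end{lem}

\begin{proof}
It suffices to treat the sets $A_T=\{z\in A:\int_T^\infty ht^{-2}dt\leq\frac18\}$, $T\geq T_0$. Take $z,z'\in A_T$ with $\delta X(T)=0$, and let $D=\sup_{t\geq T}|\delta\dot X(t)|<\infty$. Then $|\delta Y(t)|\leq D$ for $t\geq T$. Since $\ddot X=t^{-2}F(t,Y)$, we get $|\delta\dot X(t)-\delta\dot X(T)|\leq D/4$. Hence $D\leq\frac43|\delta\dot X(T)|$ and
$$|\delta v_\infty|\geq\tfrac23|\delta\dot X(T)|.$$
So on each slice $\{x\}\times\R^3$ of $\Phi_T(A_T)$, the velocity is a Lipschitz function of $v_\infty$. If $N$ is a Borel null set, every slice of $\Phi_T(A_T\cap v_\infty^{-1}(N))$ is therefore null. By Fubini and measure preservation, $A_T\cap v_\infty^{-1}(N)$ is null.
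\end{proof}

\subsection{Axisymmetric data}

\begin{proof}[Proof of Theorem \ref{sing}(ii)]
By uniqueness, $|u(t)|$ is axisymmetric. So $L=(X\wedge\dot X)_3=(Y\wedge P)_3$ is constant along characteristics. It is bounded on $\mathcal S$ and nonzero almost everywhere. Write $y^\perp=(y_1,y_2)$. If \eqref{parab} holds and $v_\infty^\perp=0$, then $|P|\geq|L|t^{1/2}$ for large $t$, and \eqref{parab} forces $L=0$. Hence $f_0$-a.e. $z$ belongs, for some integer $R$, to
$$A=\{z\in\mathcal S:Y(t,z)\in D_R\text{ for all }t\geq R\},\qquad D_R=\{|y|\leq R,\ |y^\perp|\geq1/R\}.$$
Fix $R$, and let $t\geq R$. Let $\varrho_A(t)$ be the density of the image of $\mathbf 1_Af_0\,dz$ under $Y(t)$. On $A$ the azimuthal component $L/|Y^\perp|$ of $P$ is bounded. Splitting at $|\eta|=\lambda$ therefore gives
$$\varrho_A\les\lambda^2+\lambda^{-2}\int|\eta|^2\gamma\,d\eta\qquad\text{for every }\lambda>0.$$
Optimizing pointwise, we find $\|\varrho_A\|_{L^2}^2\les\K$.

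Let $0\leq\chi\leq1$ be a smooth axisymmetric cutoff, equal to $1$ on $D_{2R}$ and supported in $D_{3R}$. Ladyzhenskaya's inequality in the two variables $(|y^\perp|,y_3)$, applied to $\chi|u|$, gives
$$\|\chi^2n\|_{L^2}^2\les\|u\|_{L^2}^2\|u\|_{H^1}^2\les1+\K.$$
By \eqref{two}, the field of $(1-\chi^2)n$ is Lipschitz on $D_R$, uniformly in time. So by \eqref{max}, condition \eqref{hlip} holds with
$$h(t,z)=C+C\,\mathsf M|\nabla^2V*(\chi^2n)|(t,Y(t,z)),$$
and $\int_Ahf_0\,dz\les1+\|\varrho_A\|_{L^2}\|\chi^2n\|_{L^2}\les1+\K$. This is integrable against $t^{-2}dt$, and Lemma \ref{crit} applies.
\end{proof}

\subsection{The dimension of the singular part}

For dyadic $T\geq2$, write $r=T^{-1/2}$ and define
$$\omega_T(v)=\frac1T\int_{T/2}^{4T}\int\frac{r\,e(t,y)}{(|y-v|+r)^2}\,dy\,dt.$$
This scale-invariant quantity controls the boson density seen by a fermion at every length scale.

\begin{prop}\label{mor}
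Suppose that $z$ satisfies \eqref{parab}, and that $\omega_T=\omega_T(v_\infty(z))$ is bounded in $T$. Put $n_\ell(t)=\ell^{-3}\int_{B(Y(t,z),\ell)}n(t,y)dy$. Then for large $T$,
$$\sup_{\ell>0}\int_T^{2T}n_\ell(t)\frac{dt}{t^2}\les_z\omega_T.$$
\end{prop}

\begin{proof}
Write $v=v_\infty(z)$ and $B=B(v,3r)$. Take $T$ so large that $|Y(t)-v|\leq r$ on $[T/2,4T]$. For $\ell\geq r$ we have $n_\ell\les r^{-1}\int(|y-v|+r)^{-2}e\,dy$, which gives the claim. Assume from now on that $\ell<r$.

The definition of $\omega_T$ and Lemma \ref{force} give
\begin{equation}\label{loc}
\frac1T\int_{T/2}^{4T}\int_{B(v,6r)}e\,dy\,dt\les r\omega_T,\qquad\frac1T\int_{T/2}^{4T}|F(t,Y)|dt\les\frac{\omega_T}r.
\end{equation}
Summing the second bound over dyadic times in \eqref{eqs} shows that $|P(t)|\les t^{1/2}$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $B_1$ and supported in $B_2$. By \eqref{mass}, the time derivative of $\int\chi(\frac{y-v}{3r})\mu\,dy$ is $O(T^{-1}\int_{B(v,6r)}e)$. Bounding a supremum by the mean plus the variation, we get
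\begin{equation}\label{locmass}
\sup_{T/2\leq t\leq4T}\int_B\mu\,dy\les r\omega_T.
\end{equation}

Let $a(y)=\chi(y/r)(|y|^2+\ell^2)^{1/2}$. The second factor is convex, and its bilaplacian is $-15\ell^4(|y|^2+\ell^2)^{-7/2}$. So, uniformly in $\ell<r$,
$$|\nabla a|\leq C,\qquad\nabla^2a\geq-Cr^{-1},\qquad-\Delta^2a\geq c\,\ell^{-3}\mathbf 1_{B_\ell}-Cr^{-3}\mathbf 1_{B_{2r}}.$$
Set $b(t,y)=a(y-Y(t))$, which is supported in $B$, and
$$I(t)=\int\nabla b\cdot(j-P\mu)\,dy,\qquad\text{so that}\qquad|I|\les r^{-1}\int_Be.$$
From \eqref{eqs}, \eqref{mass} and \eqref{mom},
\begin{align*}
t^2I'={}&\int\nabla^2b:\Pi^P-\frac14\int n\,\Delta^2b-tF(t,Y)\cdot\int\mu\nabla b\\
&+t\iint\big(\nabla b(y)-\nabla b(y')\big)\cdot\frac{y-y'}{4\pi|y-y'|^3}\,n(y)\varrho(y')\,dy\,dy',
\end{align*}
where
$$\Pi^P=\operatorname{Re}\big((\nabla-iP)u\otimes\overline{(\nabla-iP)u}\big)+\int(\eta-P)\otimes(\eta-P)\gamma\,d\eta.$$
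The matrix $\Pi^P$ is nonnegative with trace $O(te)$. So the first term is at least $-Cr^{-3}\int_Be$. In the last term, $(\nabla b(y)-\nabla b(y'))\cdot(y-y')$ is at least $-Cr^{-1}|y-y'|^2$, and it vanishes unless $y\in B$ or $y'\in B$. That term is therefore at least $-Cr^{-3}\int_B(nW+\varrho U)$. Using \eqref{locmass} for the third term, we arrive at
$$c\,n_\ell\leq t^2I'+Cr^{-3}\int_Be+Cr^{-1}\omega_T|F(t,Y)|.$$
Multiply by $t^{-2}\zeta(t/T)$, where $0\leq\zeta\in C_c^\infty(\frac12,4)$ equals $1$ on $[1,2]$. Integrate in time, by parts in the term with $I'$. By \eqref{loc} and $Tr^2=1$, the right side contributes $O(\omega_T+\omega_T^2)=O(\omega_T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}(i)]
\textbf{a. Dimension.} Fix $\alpha\in(1,2)$, and let
$$\Gamma_k=\{v:m_\infty(B(v,\ell))\leq k\ell^\alpha\text{ for all }\ell>0\}.$$
Outside $\bigcup_k\Gamma_k$ the upper $\alpha$-density of $m_\infty$ is infinite. This complement therefore has zero $\alpha$-dimensional Hausdorff measure \cite[Theorem 6.9]{Mat}. It suffices to show that each $\nu=m_\infty|_{\Gamma_k}$ is absolutely continuous, since we may then intersect the complements along a sequence $\alpha\downarrow1$.

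Every ball of radius $\ell$ has $\nu$-measure at most $k(2\ell)^\alpha$. By Fubini and Lemma \ref{pc}, $\int\omega_T\,d\nu\les T^{-(\alpha-1)/2}$. Hence, for $f_0$-a.e. $z\in A:=v_\infty^{-1}(\Gamma_k)$,
\begin{equation}\label{sum}
\sum_{T\text{ dyadic}}\omega_T(v_\infty(z))\ln T<\infty.
\end{equation}
Write $F=-\nabla V^{\lambda}*n-(V-V^{\lambda})*\nabla n$ with $\lambda=t^{-7}$. By \eqref{Vr} and \eqref{two}, condition \eqref{hlip} holds with $h=C(h_1+h_2)$, where
$$h_1=\int\frac{n(t,y)\,dy}{(|y-Y|+t^{-7})^3},\qquad h_2=t^{-7/2}\int\frac{|\nabla n(t,y)|}{|y-Y|^{5/2}}dy.$$
For $T\leq t\leq2T$ we have $h_1\les1+\sum_\ell n_\ell$, where $\ell$ runs over the $O(\ln T)$ dyadic numbers in $[T^{-7},1]$. So Proposition \ref{mor} and \eqref{sum} give $\int_1^\infty h_1t^{-2}dt<\infty$ for $f_0$-a.e. $z\in A$. Next, $\|\nabla n\|_{L^1}\les t^{1/2}$ and \eqref{crude} give
$$\int h_2f_0\,dz\les t^{-7/2}\|\varrho\|_{L^1\cap L^\infty}\|\nabla n\|_{L^1}\les1.$$
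Thus $\int_1^\infty h_2t^{-2}dt<\infty$ for $f_0$-a.e. $z$, and Lemma \ref{crit} applies.

\textbf{b. Atoms.} Fix $v$ and $\eps>0$. By Lemma \ref{pc} there is a sequence $t\to\infty$ along which $\K(t)/t\to0$. Along it, by \eqref{parab} and Chebyshev's inequality, all but $o(1)$ of the mass of $\{v_\infty=v\}$ satisfies $|Y-v|\leq\eps t^{-1/2}$ and $|P|\leq t^{1/2}$. This region has volume $O(\eps^3)$. Hence $m_\infty(\{v\})\les\eps^3$ for every $\eps$.
\end{proof}

\section{Analysis of the bosonic part}\label{boson}

\subsection{Entropy and a trace lemma}

\begin{lem}\label{entropy}
We have $\displaystyle\sup_{t\geq1}\int n\ln(1+n)\,dy<\infty$ and $\displaystyle\lim_{R\to\infty}\limsup_{t\to\infty}\int_{|y|>R}|y|^2n\,dy=0$.
\end{lem}

\begin{proof}
Define $S_L$ by $S_L(0)=S_L'(0)=0$ and $S_L''(n)=(1-n/L)_+/(1+n)$. The map $u\mapsto S_L'(|u|^2)u$ is Lipschitz, so $S_L'(n)u\in H^1$ is an admissible multiplier in \eqref{eqs}. It gives
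$$\frac d{dt}\int S_L(n)=\frac1{t^2}\int S_L''(n)\nabla n\cdot j_B\leq\frac2{t^2}\|\nabla u\|_{L^2}^2,$$
because $|\nabla n||j_B|\leq2n|\nabla u|^2$. The right side is integrable in time. Also $S_L(n)\leq n^2/2$ and $u(1)\in L^4$. As $L\to\infty$, $S_L(n)$ increases to $(1+n)\ln(1+n)-n$, and the first claim follows.

Let $\zeta_R=(|y|-R)_+$. By \eqref{mass}, $\frac d{dt}\|\zeta_Ru\|_{L^2}\leq t^{-2}\|\nabla u\|_{L^2}\les t^{-3/2}$. So $\|\zeta_Ru(t)\|_{L^2}\leq\|\zeta_Ru(T)\|_{L^2}+CT^{-1/2}$ for $t\geq T$. Since $yu(T)\in L^2$, we obtain the second claim by letting $R\to\infty$ and then $T\to\infty$.
\end{proof}

The next lemma is an elementary variant of a trace theorem of Porretta \cite{Por}.

\begin{lem}\label{trace}
Let $h\in C((0,1];L^2)\cap L^2((0,1);H^1)$ satisfy $|h|\leq1$ and $\p_\sigma h=\Div A+B$, with $A\in L^2((0,1)\times\R^3)$ and $B\in L^1((0,1)\times\R^3)$. Then $h(\sigma)$ converges in $L^2$ as $\sigma\to0$.
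\end{lem}

\begin{proof}
For $0<\eps,\eps'<\frac12$, write $[h](\sigma)=h(\sigma+\eps)-h(\sigma+\eps')$, and similarly for $A$ and $B$. Mollify the equation for $[h]$ in space, take its $L^2$ energy identity, and remove the mollification. With space-time norms over $(0,\frac12)\times\R^3$, this gives
$$\|h(\eps)-h(\eps')\|_{L^2}^2\leq\|[h](\tfrac12)\|_{L^2}^2+2\|\nabla[h]\|_{L^2_{\sigma,y}}\|[A]\|_{L^2_{\sigma,y}}+4\|[B]\|_{L^1_{\sigma,y}}.$$
The right side tends to zero as $\eps,\eps'\to0$, by continuity of $h$ at $\frac12$ and continuity of translations.
\end{proof}

\subsection{Construction of the phase correction}

\begin{proof}[Proof of Theorem \ref{main}(i)]
\textbf{a. A smooth phase.} Let $W_\infty=V*m_\infty$. If $|\varphi|\leq\mathbf 1_{B_R}$, then $\|\nabla V*\varphi\|_{L^\infty}\les_R1$. So \eqref{weak} and duality give the first of the following bounds, and \eqref{Vr} gives the second:
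\begin{equation}\label{Wconv}
\|W(t)-W_\infty\|_{L^1(B_R)}\les_Rt^{-1/2},\qquad\|W_\infty-V^r*m_\infty\|_{L^1(B_R)}\les_Rr.
\end{equation}
With $r(t)=t^{-1/8}$, define
$$\Theta(t)=\int_1^tV^{r(\tau)}*m_\infty\,\frac{d\tau}\tau,\qquad w=e^{i\Theta}u.$$
By \eqref{Vr}, $\|\nabla\Theta(t)\|_{L^\infty}\les t^{1/4}$. By \eqref{Wconv}, $\Theta(t)-\ln(t)W_\infty$ converges in $L^1_{\mathrm{loc}}$ to a real function $\Psi$. Equation \eqref{eqs} becomes
$$\p_tw=t^{-2}(\Div a+b)-icw,$$
where
$$a=\tfrac i2e^{i\Theta}\nabla u,\qquad b=\tfrac12e^{i\Theta}\nabla\Theta\cdot\nabla u,\qquad c=t^{-1}(W-V^{r(t)}*m_\infty).$$
The function $c$ is real, and
\begin{equation}\label{abc}
\|a\|_{L^2}^2+\|\nabla w\|_{L^2}^2+\|b\|_{L^2}\les\K+t^{1/2},\qquad\|c\|_{L^1(B_R)}\les_Rt^{-9/8}.
\end{equation}

\textbf{b. Renormalization.} Let $\beta(w)=w/\sqrt{1+|w|^2}$, viewed as a smooth map of $\R^2$. It is bounded, with bounded first and second derivatives. It commutes with rotations, so $D\beta(w)[iw]=i\beta(w)$. Fix $\chi\in C_c^\infty(B_R)$ with $0\leq\chi\leq1$, and let $h=\chi\beta(w)$. Since $w\in C_tH^1\cap C^1_tH^{-1}$, the chain rule applies and gives
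$$\p_th=t^{-2}\Div\big(\chi D\beta(w)a\big)+B,\qquad|B|\les\mathbf 1_{B_R}\big(t^{-2}(|a|+|a||\nabla w|+|b|)+|c|\big).$$
By \eqref{abc} and Lemma \ref{pc},
$$\int_1^\infty\Big(t^{-2}\big(\|h\|_{H^1}^2+\|a\|_{L^2}^2\big)+\|B\|_{L^1}\Big)dt<\infty.$$
In the variable $\sigma=1/t$ these are the hypotheses of Lemma \ref{trace}. Hence $\beta(w(t))$ converges in $L^2_{\mathrm{loc}}$.

The set $\{|w(t)|>L\}$ has measure $O(L^{-2})$, and $\beta^{-1}$ is Lipschitz on the image of the disc of radius $L$. So $w(t)$ converges in measure on bounded sets. By Lemma \ref{entropy} and Vitali's theorem, it converges in $L^2(\jb y^2dy)$ to some $w_\infty$. Consequently
\begin{equation}\label{uconv}
e^{i\ln(t)W_\infty}u(t)\to\phi_\infty:=e^{-i\Psi}w_\infty\quad\text{in }L^2(\jb y^2dy).
\end{equation}
This contains \eqref{phiL2}.

\textbf{c. Convergence in $H^1$.} Let $\psi=e^{-it\Delta/2}\phi$. The explicit Schr\"odinger kernel gives $\hat\psi=e^{i\Delta/2t}u$. For any $\varphi\in H^1$,
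$$\|\hat\psi-u\|_{L^2}\leq2\|w-\varphi\|_{L^2}+Ct^{-1/2}\|\nabla(e^{-i\Theta}\varphi)\|_{L^2}\leq2\|w-\varphi\|_{L^2}+Ct^{-1/4}\|\varphi\|_{H^1}.$$
Choosing $\varphi$ close to $w_\infty$ shows that the left side tends to zero. Hence $e^{i\ln(t)W_\infty}\hat\psi\to\phi_\infty$ in $L^2$. By \eqref{uconv} and $\K\les t$,
$$\|y\hat\psi\|_{L^2}=\|\nabla\phi\|_{L^2}=\|(iy+t^{-1}\nabla)u\|_{L^2}\to\|y\phi_\infty\|_{L^2}.$$
Weak convergence and convergence of norms now give strong convergence in $L^2(\jb y^2dy)$, which is \eqref{phiH1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hartree}]
The solution is global, with $\phi\in C_tH^1$ and $x\phi\in C_tL^2$ \cite{GV1}. The function $u$ solves \eqref{eqs} with $W=V*n$, and $W\in C_tW^{1,\infty}$ by Hardy's inequality. Lemma \ref{pc} holds with $\K=\frac12\|\nabla u\|_{L^2}^2$ and $\mathcal P=\frac12\int nW$. By \eqref{weak}, $n(t)$ has a weak-$*$ limit $m_\infty$, and \eqref{Wconv} follows as before. Nothing else about $W$ was used in this section. Finally, \eqref{uconv} gives $m_\infty=|\phi_\infty|^2$.
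\end{proof}

\section{Asymptotic behavior}\label{asymp}

\subsection{Asymptotic force generated by the bosons}

The integral defining $E_\infty$ converges absolutely almost everywhere, and we set $E_\infty=0$ elsewhere. Then $\M_t$ is a measure-preserving Borel bijection. Define
$$G(t,v)=\sup_{|y-v|\leq t^{-1/2}}|F(t,y)-E_\infty(v)|,\qquad\Lambda(v)=|v|+|E_\infty(v)|+\int_1^\infty G(t,v)t^{-3/4}dt.$$

\begin{lem}\label{G}
We have $\|G(t)\|_{L^1(B_R)}\les_Rt^{-1/2}\ln\jb t$. In particular $\Lambda$ is finite almost everywhere.
\end{lem}

\begin{proof}
Let $r=t^{-1/2}$ and $n_\infty=|\phi_\infty|^2$. By Lemma \ref{force},
$$G\les r\,(|\cdot|+r)^{-3}*e+|\nabla V^r*(n-n_\infty)|+|\nabla(V-V^r)|*n_\infty.$$
The integral of $(|\cdot|+r)^{-3}$ over any ball of radius $R$ is $O_R(\ln\jb t)$, which bounds the first term. For the same reason, $\|\nabla^2V^r*\varphi\|_{L^\infty}\les_R\ln\jb t$ when $|\varphi|\leq\mathbf 1_{B_R}$. Since $n(t')\to n_\infty$ in $L^1$, the second term is then bounded by duality and \eqref{weak}. For the third, \eqref{Vr} gives $\|\nabla(V-V^r)\|_{L^1}\les r$.
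\end{proof}

\subsection{Asymptotic Vlasov profile}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
\textbf{a. Backward characteristics.} Fix $R$ and let $A=\{(x,v):|x|\leq R,\ \Lambda(v)\leq R\}$. Constants may depend on $R$. For $(x,v)\in A$, let $(Y_T,P_T)$ be the characteristic that passes through $\M_T(x,v)$ at time $T$. Thus
$$P_T(T)=-x+\ln(T)E_\infty(v),\qquad Y_T(T)=v-P_T(T)/T.$$
If $3\leq t\leq T$ and $|Y_T(\tau)-v|\leq\tau^{-1/2}$ on $[t,T]$, then \eqref{eqs} gives
\begin{equation}\label{back}
|P_T(t)+x-\ln(t)E_\infty(v)|\leq\int_t^TG(\tau,v)\frac{d\tau}\tau\leq Rt^{-1/4},\qquad|Y_T(t)-v|\les\frac{\ln t}t.
\end{equation}
By a continuity argument, there is $T_0=T_0(R)$ such that \eqref{back} holds whenever $T_0\leq t\leq T$.

Let $g=C\,\mathsf M|\nabla F|$, with $C$ the constant in the first inequality of \eqref{max}. By \eqref{max} and the Gagliardo-Nirenberg inequality,
$$\|g(t)\|_{L^{6/5}}\les\|u\|_{L^{12/5}}^2\les\|\nabla u\|_{L^2}^{1/2}\les t^{1/4}.$$
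The map $(x,v)\mapsto(Y_T,P_T)(t)$ preserves measure and sends $A$ into $\{|y|\les1,\ |\eta|\les\ln t\}$. So $\int_Ag(t,Y_T(t))\,dxdv\les t^{1/4}\ln^3t$. It follows that
$$I_T(x,v)=\int_{T_0}^Tg(t,Y_T(t))\,t^{-3/2}dt$$
is bounded in $L^1(A)$, uniformly in $T$.

\textbf{b. Local convergence.} Compare the characteristics with terminal times $T<T'$, and put $D=|\delta P|+t^{1/2}|\delta Y|$. By \eqref{back}, $D(T)\les T^{-1/4}$. By \eqref{eqs} and \eqref{max}, almost everywhere on $[T_0,T]$,
$$-D'\leq t^{-3/2}\big(1+g(t,Y_T)+g(t,Y_{T'})\big)D.$$
Hence $D(T_0)\les T^{-1/4}\exp(I_T+I_{T'})$. By Chebyshev's inequality, the measure-preserving maps $\Omega_T=\Phi_{T_0}\circ\Phi_T^{-1}\circ\M_T$ are Cauchy in measure on $A$. Now $f(T)\circ\M_T=f(T_0)\circ\Omega_T$. Approximating $f(T_0)$ in $L^1$ by functions in $C_c$, we see that this family is Cauchy in $L^1(A)$. It is bounded in $L^1\cap L^\infty$, and the sets $A$ exhaust $\R^6$ up to a null set. This proves \eqref{floc}.

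\textbf{c. The mass of the limit.} The $v$-marginal of $f(t)\circ\M_t$ is $m(t)$. Testing against nonnegative functions in $C_c(\R^3_v)$ and using Fatou's lemma gives $(\int f_\infty dx)dv\leq m_\infty$. The left side is absolutely continuous, so it is at most $\mac$. It remains to show that $\|f_\infty\|_{L^1}\geq\mac(\R^3)$.

Let $N$ be a Borel null set that carries $\msing$ and contains $\{\Lambda=\infty\}$. Consider $z$ satisfying \eqref{parab} with $v_\infty\notin N$. For large $t$ we have $|F(t,Y)-E_\infty(v_\infty)|\leq G(t,v_\infty)$, so $P(t)-\ln(t)E_\infty(v_\infty)$ converges. By \eqref{parab} and $\dot X=Y+P/t$, also $|\dot X-v_\infty|=O(t^{-1}\ln t)$.

Given $\eps>0$, we can therefore find $R$ and a set $Z\subset v_\infty^{-1}(N^c)$ with $\int_Zf_0\geq\mac(\R^3)-\eps$, on which, for all $t\geq R$,
$$\Lambda(v_\infty)\leq R,\qquad\frac{d\mac}{dv}(v_\infty)\leq R,\qquad|P-\ln(t)E_\infty(v_\infty)|\leq R,\qquad|\dot X-v_\infty|\leq t^{-1/2}.$$
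We have $\M_t^{-1}\circ\Phi_t=(-P+\ln(t)E_\infty(\dot X),\dot X)$. Compare both $E_\infty(\dot X)$ and $E_\infty(v_\infty)$ with $F(t,\dot X)$. On $Z$, the first component is then bounded by
$$R+\ln(t)\big(G(t,\dot X)+G(t,v_\infty)\big).$$
The image of $\mathbf 1_Zf_0\,dz$ under $v_\infty$ has density at most $R$. Its image under $\dot X(t)$ has density $O(\ln^3t)$, because $z\mapsto(P,\dot X)$ preserves measure and $|P|\les\ln t$ on $Z$. By Lemma \ref{G},
$$\ln(t)\int_Z\big(G(t,\dot X)+G(t,v_\infty)\big)f_0\,dz\les t^{-1/2}\ln^5t.$$
So $\M_t^{-1}\circ\Phi_t$ sends all but $o(1)$ of the mass of $Z$ into the fixed compact set $\{|x|,|v|\leq R+1\}$. By \eqref{floc}, $\|f_\infty\|_{L^1}\geq\mac(\R^3)-\eps$. This proves the first identity in \eqref{defect}. The second follows from
$$\|f(t)\circ\M_t-f_\infty\|_{L^1}=\|f_0\|_{L^1}-\|f_\infty\|_{L^1}+2\|(f_\infty-f(t)\circ\M_t)_+\|_{L^1},$$
where the last term tends to zero by dominated convergence.
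\end{proof}

\subsection{Sharp decay}

\begin{proof}[Proof of Theorem \ref{decay}]
In this proof implicit constants depend only on $R$, $s$ and $\delta$, while $C_T$ may also depend on $T$. Tildes refer to the solution with data $(\tilde f_0,\tilde\phi_0)$.

\textbf{a. Bounds for all data in $\mathcal D_R$.} Energy conservation and Hardy's inequality give $\|E\|_{L^\infty}\les1$. So on $[0,T]$, characteristics starting in $\{|z|\leq R\}$ are bounded by $C_T$, and $\|\rho\|_{L^\infty}\leq C_T$. We have
$$\|V*h\|_{W^{1,\infty}}+\|\Delta V*h\|_{L^\infty}\les\|h\|_{L^1\cap L^\infty},$$
so multiplication by $V*h$ is bounded on $H^k$ for $0\leq k\leq2$. Hence $\|\phi\|_{H^s}\leq C_T$ on $[0,T]$.

Let $N(t)=1+\sup_{1\leq\tau\leq t}\|\varrho(\tau)\|_{L^\infty}$. Freeze the potential, so that $\phi_0\mapsto u(t)$ is a linear isometry of $L^2$. On $[0,1]$, commute the equation once and twice with $x+it\nabla$. This shows that $\phi_0\mapsto u(1)$ is bounded from $\jb x^{-2}L^2$ to $H^2$. For $t\geq1$, the identity $[\Delta,W]=2\nabla W\cdot\nabla-\varrho$ gives, for $H^2$ solutions of the linear equation,
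$$\tfrac d{dt}\|\nabla u\|_{L^2}\les t^{-1}N\|u\|_{L^2},\qquad\tfrac d{dt}\|\Delta u\|_{L^2}\les t^{-1}N\|u\|_{H^1}.$$
By interpolation and \eqref{Lip}, our solution satisfies
\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\les N(t)^2\ln^2\jb t,\qquad\|F(t)\|_{W^{1,\infty}}\les N(t)^4\ln^4\jb t.
\end{equation}

\textbf{b. The reference solution.} We claim that $\|\nabla\tilde u(t)\|_{L^2}\les\ln\jb t$. This is clear if one component vanishes. In the spherically symmetric case, Newton's theorem shows that $\tilde E$ points outward. So the characteristic starting at $(x,v)$ solves $\ddot{\tilde X}=c(t)\tilde X$ for a locally bounded scalar $c\geq0$. Hence $\tilde X(t)=a(t)x+b(t)v$ with scalars $a,b$, and $b(t)\geq t$. Taking the cross product with $x$ gives $|x\wedge v|\leq|x||\tilde Y(t)|$. Therefore
$$\int_{B_\ell}\tilde\varrho\,dy\leq R\,\big|\{|(x,v)|\leq R:|x\wedge v|\leq\ell|x|\}\big|\les\ell^2\qquad\text{for all }\ell>0.$$
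By Newton's theorem again, $\|\nabla\tilde W\|_{L^\infty}\les1$, and the claim follows from \eqref{eqs}. Lemma \ref{force} now gives $|\tilde P(t,z)|\les\ln^3\jb t$ for all $|z|\leq R$.

\textbf{c. Stability on $[0,T]$.} We use an estimate of Loeper's type \cite{Loe}. Let
$$d(t)=\sup_{|z|\leq R}|\Phi_t-\tilde\Phi_t|+\|\phi-\tilde\phi\|_{H^1}.$$
By interpolation $d(0)\les\eps^{1-1/s}$, and by Hardy's inequality $\|E-\tilde E\|_{L^\infty}\les d$. Both $X(t)$ and $\tilde X(t)$ map Lebesgue measure on $\{|z|\leq R\}$ to a density bounded by $C_T$. So for $\zeta\in C_c^\infty$, \eqref{max} and Sobolev's inequality give
$$\Big|\int\zeta(\rho-\tilde\rho)\Big|\leq\int|\zeta(X)-\zeta(\tilde X)|f_0\,dz+\int|\zeta(\tilde X)||f_0-\tilde f_0|\,dz\leq C_T(d+\eps^{5/6})\|\nabla\zeta\|_{L^2}.$$
This bounds $V*(\rho-\tilde\rho)$ in $\dot H^1\subset L^6$. Since $H^s\subset L^\infty\cap W^{1,3}$, it also bounds $(V*(\rho-\tilde\rho))\tilde\phi$ in $H^1$. Duhamel's formula, the characteristic equations and \eqref{Lip} yield
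$$d(t)\leq d(0)+C_T\int_0^t(d+\eps^{5/6})\,d\tau.$$
So if $\eps$ is small in terms of $R$, $s$ and $T$, then
$$|P(t,z)|\leq Q:=C\ln^3\jb T\qquad\text{for }z\in\mathcal S,\ 1\leq t\leq T,$$
with $C$ independent of $T$. In particular $N(T)\les Q^3$.

\textbf{d. Bootstrap from time $T$.} This step follows the idea of \cite{BD}. Suppose that $t>T$ and
\begin{equation}\label{boot}
\int_T^t\|\nabla F(\tau)\|_{L^\infty}\tau^{-2}d\tau\leq\tfrac14.
\end{equation}
Take two characteristics from $\mathcal S$ with $\delta Y(t)=0$, and let $D=\sup_{[T,t]}|\delta P|$. By \eqref{eqs}, $|\delta Y(\tau)|\leq D/\tau$ on $[T,t]$, and then $D\leq2Q+D/4$. So each $\gamma(t,y,\cdot)$ is supported in a set of diameter at most $3Q$. The same holds at earlier times, whence $N(t)\les Q^3$. By \eqref{Hs}, the left side of \eqref{boot} is then $O(T^{-1}\ln^{40}\jb T)$. Fix $T=T(R,s)$ so that this is at most $\frac18$, and then fix $\eps$. By continuity, \eqref{boot} holds for all $t>T$. Thus $\sup_tN(t)\les1$, which gives the decay of $\rho$ and shows that $m_\infty\in L^\infty$.

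\textbf{e. Rates.} We conclude as in \cite{HN}. By \eqref{Hs} and \eqref{eqs}, $|P|\les\ln^5\jb t$ on $\mathcal S$. Since $\p_tW=-t^{-2}\Div(V*j_F)$, we get $\|W(t)-W_\infty\|_{L^\infty}\les t^{-1}\ln^5\jb t$. The profile $\hat\psi=e^{i\Delta/2t}u$ satisfies
$$it\,\p_t\hat\psi-W_\infty\hat\psi=(e^{i\Delta/2t}-1)(Wu)+(W-W_\infty)u+W_\infty(u-\hat\psi).$$
Because $s-2\delta>\frac32$, we have $\|(e^{i\Delta/2t}-1)h\|_{L^2\cap L^\infty}\les t^{-\delta}\|h\|_{H^s}$. Apply this with a slightly larger $\delta$ to absorb the logarithms in \eqref{Hs}. Then $u-\hat\psi$ and the right side above are both $O(t^{-\delta})$ in $L^2\cap L^\infty$. Integrating the equation for $e^{i\ln(t)W_\infty}\hat\psi$, we obtain
$$\|e^{i\ln(t)W_\infty}u(t)-\phi_\infty\|_{L^2\cap L^\infty}\les t^{-\delta}.$$
Since $u(1)\in H^s$, this gives $\|u(t)\|_{L^\infty}\les1$, and hence $\|F(t)\|_{L^\infty}\les1$. Undoing the rescaling proves the remaining claims for $t\geq1$. For $t\leq1$, the decay estimates follow from step a.
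\end{proof}

\end{document}
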